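# The Tate, Beilinson and Parshin conjectures for moduli of $\mathcal D$-shtukas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tate, Beilinson and Parshin conjectures for the odd-dimensional projective moduli spaces of quaternionic shtukas with legs at distinct closed points. For division algebras of degree 2 or 3 and any number of legs, we prove these conjectures outside the middle weight. This includes Parshin's conjecture for the modular surfaces of Laumon, Rapoport and Stuhler. The proof does not compare these varieties with curves or abelian varieties. It rests on a Poisson summation formula for Hecke correspondences which holds modulo rational equivalence.

## 1. Introduction and statement of results

Let $k$ be a finite field of characteristic $p$ and $X$ a smooth projective $k$-scheme. We write $CH^j(X)$ for its Chow groups with rational coefficients, and $K_i(X)^{(j)}=CH^j(X,i)$ for the part of weight $j$ of $K_i(X)_{\mathbb Q}$. In the notation of Tabuada [Tab], the conjectures of Tate, Beilinson and Parshin read as follows.

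Conjecture $T^l(X)$, $l\ne p$: *Algebraic classes span $H^{2j}(X_{\bar k},\mathbb Q_l(j))^{\mathrm{Gal}(\bar k/k)}$ for all $j$.*

Conjecture $T^p(X)$: *Algebraic classes span the Frobenius invariants of $H^{2j}_{\rm crys}(X)(j)$ for all $j$.*

Conjecture $ST(X)$: *The order of the pole of $\zeta(X,s)$ at $s=j$ is the dimension of $CH^j(X)/_{\sim\rm num}$.*

Conjecture $B(X)$: *Numerically trivial elements of $CH^*(X)$ are zero.*

Conjecture $P(X)$: *The groups $K_i(X)$, $i\ge1$, are torsion.*

Soulé [Sou] approached the last two conjectures through polynomial identities satisfied by Frobenius modulo rational equivalence. Building on this and on Geisser's work [Gei], Kahn [Kah] deduced them from Tate's conjecture when the Chow motive of $X$ is of abelian type. A recent preprint [OAI] obtains Tate's conjecture for all abelian varieties over finite fields. Tabuada [Tab] showed that homological projective duality preserves the conjectures, and obtained new examples by reduction to dimension at most one.

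As far as I know, every case of Parshin's conjecture in the literature concerns a motive of abelian type. Here we treat varieties of arbitrarily large dimension for which no such description is known. The identity needed for Soulé's argument will come from automorphic forms.

### Moduli of $\mathcal D$-shtukas

Let $C$ be a smooth projective geometrically connected curve over $\mathbb F_q$, with function field $F$ and adele ring $\mathbb A$. Let $D$ be a central division $F$-algebra of dimension $n^2$. Consider the moduli space $X_N\to U\subset C^r$ of $\mathcal D$-shtukas with $r\ge1$ simple legs and level $N$; see §2.2. It is smooth of relative dimension
$$d:=r(n-1).$$
We assume throughout that $X_N$ is a projective $U$-scheme. For large $N$, this holds as soon as $D$ is sufficiently ramified.

A *shtuka variety* is the fibre of $X_N$ over a point of $U(k)$ whose coordinates lie over pairwise distinct closed points $x_1,\dots,x_r$ of $C$. Here $k$ is any finite extension of $\mathbb F_q$.

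**Theorem 1.1.** *Let $X$ be a shtuka variety with $n\in\{2,3\}$, and let $j\neq d/2$.*

1. *We have $K_i(X)^{(j)}=0$ for all $i\ge1$.*
2. *Numerically trivial elements of $CH^j(X)$ are zero.*
3. *The conjectures $T^l(X)$, $T^p(X)$ and $ST(X)$ hold in codimension $j$.*

**Corollary 1.2.** *Let $X$ be a shtuka variety.*

1. *If $n=2$ and $r$ is odd, then $T^l(X)$, $T^p(X)$, $ST(X)$, $B(X)$ and $P(X)$ hold.*
2. *If $X$ is a surface, then $B(X)$ and $P(X)$ hold.*

In even dimension, we also obtain the middle weight for most positions of the legs.

**Theorem 1.3 (General legs).** *Let $n=2$, let $r$ be arbitrary, and assume that $N$ avoids some place where $D$ ramifies. Fix $x_2,\dots,x_r$. For $x_1$ in a set of closed points of density one, all five conjectures hold for every shtuka variety with legs over $x_1,\dots,x_r$.*

Density one means that the proportion among the closed points of degree $f$ tends to $1$ as $f\to\infty$.

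**Example 1.4.** For $n=2$, shtuka varieties are the function field counterparts of the reductions of compact quaternionic Shimura varieties. They occur in every dimension and characteristic, in infinite étale towers. For $n=3$ and $r=1$, they include the reductions of the modular surfaces of $\mathcal D$-elliptic sheaves [LRS].

**Remark 1.5.** The main content of these results concerns $B$ and $P$. In the cases covered, the cuspidal cohomology contains no Tate classes, so no new cycles have to be constructed. I do not settle the middle weight for arbitrary legs, nor the case $n\ge4$.

### Frobenius and Hecke correspondences

Call a cycle class on a product *decomposable* if it is a sum of external products. For $Y$ smooth and projective, let $\overline{\rm Corr}(Y)$ be the algebra $CH^{\dim Y}(Y\times Y)$ modulo the ideal of decomposable classes. Theorem 1.1 follows from a form of the Riemann hypothesis which holds modulo rational equivalence.

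**Theorem 1.6.** *Let $X$ be a shtuka variety with $n\in\{2,3\}$, and let $\mathrm{Fr}$ be its Frobenius endomorphism over $k$. There is a nonzero $Q\in\mathbb Q[t]$, all of whose complex roots have absolute value $|k|^{d/2}$, such that $Q(\mathrm{Fr})=0$ in $\overline{\rm Corr}(X_{\bar k})$.*

To prove it, we first place the legs over the generic point of $C$. The tower $(X_{N'})_{N'}$ then carries an action of $G=\mathbb B^\times$, where $\mathbb B$ is a central simple algebra over $\mathbb A$; see §2.3. A function $h\in C_c^\infty(G)$ defines a Hecke correspondence $T(h)$.

Let $1_m$ be the characteristic function of $G_m:=\{g:|\mathrm{Nrd}\,g|=q^{-m}\}$. For a Schwartz function $\Phi$ on $\mathbb B$ with Fourier transform $\widehat\Phi$, put $\Phi^*(g):=\widehat\Phi(g^{-1})$. Characters of $\mathbb A^\times$ are viewed on $G$ through the reduced norm.

**Theorem 1.7 (Poisson formula).** *Let $n\ge2$. For every $\Phi$, every $m\in\mathbb Z$, every finite order character $\chi$ of $\mathbb A^\times/F^\times$, and all sufficiently large $N'$, we have*
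$$T(1_m\chi\Phi)=(-1)^dq^{nm}\,T(1_m\chi\Phi^*)\qquad\text{in }\overline{\rm Corr}(X_{N'})_{\mathbb C}.$$

Through the first factor, $G$ acts smoothly on
$$\mathcal V:=\varinjlim_{N'}\ CH^d(X_{N'}\times X_N)_{\mathbb C}/(\text{decomposable classes}).$$

**Theorem 1.8 (Automorphy).** *Let $n\in\{2,3\}$. The place-by-place Jacquet–Langlands transfer of any irreducible subquotient of $\mathcal V$ is a cuspidal automorphic representation of $GL_n(\mathbb A)$, with central character of finite order.*

### Related work

Cycles of horizontal sections on moduli of shtukas, and their Fourier duality, are due to Feng, Yun and Zhang [FYZ1, FYZ2]. The closest result to Theorem 1.7 is the theorem of Feng and Khan [FK] on the modularity of unitary theta series in the Chow group of the generic locus. Their proof uses motivic sheaves, whereas ours is a Chern class computation on a blow-up.

Generating series of Hecke correspondences on Shimura curves are studied in [YZZ]. Yun and Zhang [YZ, Thm. 1.1] obtained an automorphic decomposition of a numerical subquotient of a Chow group of rank two shtukas. In §5 we follow Godement–Jacquet [GJ] and the converse theorems of [JL, JPSS1]. The congruence relation of §6 is the Eichler–Shimura relation, introduced for shtukas by Drinfeld.

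## 2. Preliminaries

### 2.1. Correspondences

We use the intersection theory of [Ful]. Decomposable classes are stable under pull-back and push-forward along either factor, under specialization, and under composition with arbitrary correspondences.

For an $\mathbb F_q$-scheme $S$, the letter $\sigma$ denotes the $q$-Frobenius of $S$, and also the induced endomorphism of $C\times S$.

### 2.2. $\mathcal D$-shtukas

Assume that $D_v$ is a division algebra for at least one place $v$. This is automatic when $n$ is prime. Fix signs $\epsilon_1,\dots,\epsilon_r\in\{\pm1\}$ and put $e=\sum\epsilon_i$.

If $e=0$, let $\mathcal D$ be a maximal $\mathcal O_C$-order in $D$ and put $\mathfrak P=\mathcal D$. All references to $\infty$ are then to be ignored.

If $e\neq0$, fix $\infty\in C(\mathbb F_q)$ at which $D$ splits. Let $\mathcal D$ be an order which is Iwahori at $\infty$ and maximal elsewhere. Let $\mathfrak P$ be the ideal equal to the radical at $\infty$ and to $\mathcal D$ elsewhere.

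Choose generators $\delta_v$ of $\mathfrak P_v$ such that $\delta_v=1$ for $v\ne\infty$ and $\delta_\infty^n$ is a uniformizer of $F_\infty$. Let $C^\circ$ be the complement of $\infty$ and of the ramified places of $D$.

A *$\mathcal D$-shtuka* over $S$ consists of:

- legs $\xi_1,\dots,\xi_r\colon S\to C^\circ$ with disjoint graphs;
- a locally free right $\mathcal D\boxtimes\mathcal O_S$-module $\mathcal E$ of rank one;
- an isomorphism $\tau\colon(\sigma^*\mathcal E)\mathfrak P^e\to\mathcal E$ away from the legs, such that near $\xi_i$ the map $\tau^{\epsilon_i}$ is regular, with cokernel locally free of rank $n$ on the graph of $\xi_i$.

The *standard object* at $v$ is $\mathcal D_v\widehat\otimes\mathcal O_S$, with $\tau$ equal to left multiplication by $\delta_v^{-e}$. Its endomorphism ring over $\overline{\mathbb F}_q$ is
$$\mathfrak B_v=\{b\in\mathcal D_v\widehat\otimes\overline{\mathbb F}_q: b=\delta_v^{-e}\sigma(b)\delta_v^e\}.$$
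This is an order in a central simple algebra $\mathbb B_v$, and $\mathfrak B_v\widehat\otimes\overline{\mathbb F}_q=\mathcal D_v\widehat\otimes\overline{\mathbb F}_q$. We have $\mathbb B_v=D_v$ for $v\ne\infty$, while $\mathbb B_\infty$ has invariant $\pm e/n$. Put $\mathfrak B=\prod\mathfrak B_v$ and $\mathbb B=\prod'\mathbb B_v$. In particular,
$$\text{if }n=2,\text{ the number of ramified places of }\mathbb B\text{ is congruent to }r\bmod2.\tag{2.1}$$

A *level structure* along a finite subscheme $N\subset C$ avoiding the legs is an isomorphism between the standard object and $(\mathcal E,\tau)$ over $N\times S$. Let $U\subset(C^\circ\setminus N)^r$ be the complement of the diagonals, and let $\mathrm{Sht}_N\to U$ be the moduli stack. Fix an idele $a$ of positive degree and put $X_N=\mathrm{Sht}_N/a^{\mathbb Z}$.

We recall the basic geometry from [Laf1, LRS, Lau1, Lau2]. The stack $\mathrm{Sht}_N$ is smooth over $U$ of relative dimension $d$. The Frobenius pull-back of a first order deformation is trivial. Hence first order deformations with fixed legs are the same as deformations of the $r$ modifications, each of which is a point of $\mathbb P^{n-1}$.

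For large $N$, the space $X_N$ is projective over $U$ if $r=e=1$ [LRS, §§4–6], or if $D_v$ is a division algebra at sufficiently many places ([Lau1, §1.4], [Lau2, Thm. 1.13]). Lau treats $e=0$. For $e\ne0$, forgetting the Iwahori chain gives a projective morphism to one of his spaces with an additional leg at $\infty$.

### 2.3. The Hecke action

Let $\Omega\supset\overline{\mathbb F}_q$ be algebraically closed. We say that legs in $U(\Omega)$ are *generic* if each lies over the generic point of $C$. In Theorems 1.7 and 1.8, in this subsection, and in §§4–5, all moduli spaces are fibres over fixed generic legs.

Every level $N'\supset N$ is then allowed. Let $K_{N'}$ be the kernel of $\mathfrak B^\times\to(\mathfrak B/N')^\times$. By Lang's theorem, $X_{N'}\to X_N$ is an étale Galois cover with group $K_N/K_{N'}$.

A point at infinite level is a triple $s=(\mathcal E,\tau,\eta)$. For $g\in G$, the point $sg$ is obtained by replacing the completion of $\mathcal E$ at each $v$ with $\eta_v(g_v\mathcal D_v\widehat\otimes\mathcal O_S)$, and $\eta$ with $\eta g$. The central subgroup $F^\times a^{\mathbb Z}$ acts trivially on the tower $(X_{N'})$.

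For $K=K_{N'}$, let $[KgK]$ be the finite étale correspondence $s\mapsto\sum_{g'K\subset KgK}sg'$. Fix a Haar measure on $G$. For a bi-$K$-invariant function $h$ of compact support, put
$$T(h)=\mathrm{vol}(K)\sum_{KgK}h(g)[KgK].$$
The space $\mathcal V^K$ is the term of level $N'$ in the limit defining $\mathcal V$, and $T(h)$ acts on it as $\int_Gh(g)\,g\,dg$.

A compact subset of $\mathbb B$ meets $G_m$ in a compact set, which is empty for $m\ll0$. Thus both sides of Theorem 1.7 are defined.

## 3. Cycles of horizontal sections

Let $Y$ be a smooth equidimensional variety over a field containing $\mathbb F_q$. Let $\mathcal A$ and $\mathcal B$ be vector bundles of ranks $\rho$ and $\rho+d$, where $d\ge1$. Let
$$\iota\colon\mathcal A\to\mathcal B,\qquad\iota'\colon\sigma^*\mathcal A\to\mathcal B$$
be embeddings as subbundles. On total spaces, consider the $Y$-morphism
$$u\colon\mathcal A\to\mathcal B,\qquad u(w)=\iota(w)-\iota'(\sigma^*w).$$
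Let $z\colon Z=u^{-1}(0)\to Y$ be its kernel. Let $[Z]=0^![\mathcal A]$ be the refined pull-back along the zero section of $\mathcal B$.

**Proposition 3.1.**

1. *The morphism $z$ is finite, and $z_*[Z]=q^\rho c_d(\mathcal B/\iota'\sigma^*\mathcal A)$. The zero section is open and closed in $Z$, and contributes $c_d(\mathcal B/\iota\mathcal A)$.*
2. *Assume that $\mathcal B=\iota\mathcal A+\iota'\sigma^*\mathcal A$. Let $\lambda\colon\mathcal B\to\mathcal O_Y$ be linear, put $\mu=\lambda\iota$, and assume that $\lambda\iota'=\sigma^*\mu$. Then $Z$ is the disjoint union of the loci $Z_c=\{\mu=c\}$, $c\in\mathbb F_q$. If the zero scheme $W$ of $\lambda$ is smooth of codimension $d$, or empty, then for every nontrivial character $\psi_0$ of $\mathbb F_q$,*
$$\sum_{c\in\mathbb F_q}\psi_0(c)\,z_*[Z_c]=(-1)^dq^\rho[W].$$

*Proof.* (1) The family $u_t=t\iota-\iota'\sigma^*$ is a finite morphism $\mathcal A\times\mathbb A^1\to\mathcal B\times\mathbb A^1$. Indeed, a local left inverse of $\iota'$ expresses the $q$-th power of each fibre coordinate of $\mathcal A$ as a linear form in these coordinates plus a function from the target.

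It follows that $u_*[\mathcal A]=u_{0*}[\mathcal A]=q^\rho[\iota'\sigma^*\mathcal A]$. Intersecting with the zero section gives the formula. The fibrewise differential of $u$ is $\iota$, so $z$ is unramified. The last assertion is then the excess intersection formula.

(2) On $Z$ we have $\mu(w)=\lambda\iota'(\sigma^*w)=\mu(w)^q$, which gives the decomposition. Scaling by $\mathbb F_q^\times$ shows that the classes $z_*[Z_c]$, $c\neq0$, are equal. The sum to be computed is therefore
$$\frac{q\,z_*[Z_0]-z_*[Z]}{q-1}.\tag{3.1}$$

Let $b\colon\widetilde Y\to Y$ be the blow-up of $W$, with exceptional divisor $E$ and ideal $\mathcal I=\mathcal O(-E)$. The classes $z_*[Z_c]$ commute with $b^*$, and $b_*b^*=\mathrm{id}$. So we may compute on $\widetilde Y$.

There $\lambda$ maps onto $\mathcal I$. So does $\mu$, because the image of $\lambda$ is generated by the image of $\mu$ and its $q$-th powers. Hence $\mathcal A'=\ker\mu$ and $\mathcal B'=\ker\lambda$ are subbundles of corank one. With the restrictions of $\iota$ and $\iota'$, they form a datum as in (1).

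As morphisms from $\mathcal A$ to the line bundle $\mathcal I$, we have $\lambda\circ u=(1-\mu^{q-1})\mu$, and the first factor is a unit near $Z_0$. Near $Z_0$, the morphism $u$ is thus transverse to $\mathcal B'$, with inverse image $\mathcal A'$. By functoriality of refined pull-backs, $[Z_0]$ is the class attached to $(\mathcal A',\mathcal B')$.

Put $\mathcal Q=\mathcal B/\iota'\sigma^*\mathcal A$. In $K_0(\widetilde Y)$ we have $\mathcal B'-\sigma^*\mathcal A'=\mathcal Q-\mathcal I+\mathcal I^{q}$. By (1), the pull-back of (3.1) is the part of degree $d$ of
$$\frac{q^\rho}{q-1}\,c(\mathcal Q)\Big(\frac{1-qE}{1-E}-1\Big)=-q^\rho c(\mathcal Q)\,(E+E^2+\cdots).$$
Finally, $b_*E^i=0$ for $0<i<d$, and $b_*E^d=(-1)^{d-1}[W]$. ∎

## 4. Proof of Theorem 1.7

Fix a nonzero rational differential $\omega$ on $C$. For $x,y\in\mathbb B$, put
$$\langle x,y\rangle=\sum_v\mathrm{Tr}_{\kappa(v)/\mathbb F_q}\mathrm{Res}_v(\mathrm{Trd}(xy)\,\omega).$$
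The Fourier transform is $\widehat\Phi(y)=\int\Phi(x)\psi_0(\langle x,y\rangle)\,dx$, for the self-dual measure. A *lattice* is a compact open two-sided $\mathfrak B$-submodule $\Lambda\subset\mathbb B$. Its annihilator is denoted by $\Lambda^\perp$.

Write $K=K_{N'}$. Let $S_j\subset\mathrm{Sht}_{N'}$ be the projective variety on which $\deg\mathcal E=\deg\mathcal D-nj$. Elements of $G_m$ take $S_j$ to $S_{j+m}$. It suffices to prove the identity on $Y=S_j\times S_{j+m}$ for finitely many $j$, representing the orbits of $a^{\mathbb Z}$. Let $s=(\mathcal E,\tau,\eta)$ and $s'=(\mathcal E',\tau',\eta')$ be the two universal objects.

**The bundles of homomorphisms.** Let $\mathcal H(\Lambda)$ be the modification of $\mathcal Hom_{\mathcal D}(\mathcal E',\mathcal E)$, at finitely many closed points of $C$, whose completion at each $v$ is $\eta(\Lambda_v\widehat\otimes\mathcal O_Y)\eta'^{-1}$. It does not depend on the level structures. Define $\mathcal H'(\Lambda)$ by exchanging $s$ and $s'$. The reduced trace and $\omega$ identify $\mathcal H'(\Lambda^\perp)$ with the Serre dual of $\mathcal H(\Lambda)$.

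The fibrewise Euler characteristic satisfies
$$q^{\mathrm{Eu}(\mathcal H(\Lambda))}=q^{nm}\,\mathrm{vol}(\Lambda).\tag{4.1}$$
Indeed, the ratio of the two sides is independent of $\Lambda$. It is independent of $m$, since
$$\deg\mathcal Hom_{\mathcal D}(\mathcal E',\mathcal E)=\deg\mathcal D+\deg\mathcal E-\deg\mathcal E'.$$
For $s=s'$, its square is $1$ by Serre duality and $\mathrm{vol}(\Lambda)\mathrm{vol}(\Lambda^\perp)=1$.

The maps $\tau,\tau'$ identify $\sigma^*\mathcal H$ with $\mathcal H$ away from the legs. Put
$$\mathcal H^\sharp=\mathcal H+\sigma^*\mathcal H,\qquad\mathcal H^\flat=\mathcal H\cap\sigma^*\mathcal H.$$
Near a leg with local equation $t$, Morita equivalence turns the two modifications into inclusions of rank $n$ bundles $E_1\subset E$ and $E_1'\subset E'$ of colength one. The quotients of $\mathcal H^\sharp$ by $\mathcal H$ and by $\sigma^*\mathcal H$ at this leg are, in an order depending on its sign,
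$$\mathcal Hom(E'/E'_1,\,E_1/tE)\qquad\text{and}\qquad\mathcal Hom(E_1'/tE',\,E/E_1).\tag{4.2}$$
Both are external tensor products on $Y$, of rank $n-1$. In particular, their Chern classes are decomposable.

**Horizontal sections.** Let $S$ be a $Y$-scheme. A section $x$ of $\mathcal H(\Lambda)$ over $C\times S$ is *horizontal* if $x=\sigma^*x$. It then has a matrix $[x]=\eta^{-1}x\eta'\in\Lambda$, well defined up to $K$ on both sides.

**Lemma 4.1.** *The scheme of horizontal sections of $\mathcal H(\Lambda)$ is the disjoint union of the zero section and of the Hecke correspondences $[KgK]$ with $g\in\Lambda\cap G_m$.*

*Proof.* Two horizontal sections which agree modulo a square-zero ideal have the same Frobenius pull-back, and so are equal. Thus the scheme is unramified over $Y$, and the zero section is open and closed.

Let $x\ne0$ at a geometric point. At a place where $\mathbb B_v$ is a division algebra, $[x]_v$ is nonzero and hence invertible. So $\det x\ne0$. The legs cancel in $\det\mathcal E\otimes(\det\mathcal E')^{-1}$, so the divisor of $\det x$ is stable under $\sigma$. It therefore lies over closed points of $C$. Its degree is fixed and its poles are bounded, so only finitely many divisors occur.

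Consequently, over any base, a horizontal section which is nonzero on each fibre is an isomorphism outside a fixed finite set of closed points of $C$. It has $[x]\in G_m$, and it identifies $s'$ with $s[x]$. Conversely, $g\in\Lambda\cap G_m$ gives a horizontal section $sg\to s$ with matrix $g$. These constructions are mutually inverse. ∎

**The case $\chi=1$.** Choose a lattice $\Lambda_1$ containing the support of $\Phi$, so large that $H^1$ of $\mathcal H^\flat(\Lambda_1)$ vanishes on every fibre. This choice is independent of $N'$. By linearity we may assume that, for some $y\in\mathbb B$,
$$\Phi(x)=1_{\Lambda_1}(x)\,\psi_0(-\langle x,y\rangle),\qquad\widehat\Phi=\mathrm{vol}(\Lambda_1)\,1_{y+\Lambda_1^\perp}.$$
Choose a lattice $\Lambda_0\subset\Lambda_1$ with $y\in\Lambda_0^\perp$. Take $N'$ so large that its ideal kills $\Lambda_1/\Lambda_0$.

Let $\mathcal A$ and $\mathcal B$ be the direct images on $Y$ of $\mathcal H(\Lambda_1)$ and $\mathcal H^\sharp(\Lambda_1)$. They form a datum as in §3, and the vanishing of $H^1$ gives $\mathcal B=\iota\mathcal A+\iota'\sigma^*\mathcal A$. The scheme $Z$ is the scheme of Lemma 4.1. Away from the zero section it is smooth of the expected dimension $d$, so there $[Z]$ is the fundamental class. By (4.2), both Chern classes in Proposition 3.1(1) are decomposable.

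Suppose that $y\in\Lambda_1^\perp$. Then $T(1_m\Phi)$ is decomposable by Proposition 3.1(1). Also $T(1_m\Phi^*)=0$, because $\mathcal H'(\Lambda_1^\perp)$ has no nonzero sections. This proves the formula.

Suppose that $y\notin\Lambda_1^\perp$. The level structures give a linear form
$$\lambda\colon\mathcal B\longrightarrow(\Lambda_1/\Lambda_0)\otimes_{\mathbb F_q}\mathcal O_Y\xrightarrow{\ -\langle\cdot,y\rangle\ }\mathcal O_Y.$$
Since they are compatible with $\tau$ and $\tau'$, we have $\lambda\iota'=\sigma^*(\lambda\iota)$. To find the zero scheme $W$ of $\lambda$, consider
$$0\to\mathcal H'^\flat(\Lambda_1^\perp)\to\mathcal H'^\flat(\Lambda_0^\perp)\to(\Lambda_0^\perp/\Lambda_1^\perp)\otimes\mathcal O_Y\to0.$$
By Serre duality, the first term has direct image zero and first higher direct image $\mathcal B^\vee$, compatibly with base change. The connecting map sends $y$ to $\pm\lambda$. Hence $\lambda$ vanishes on $S$ exactly when $y$ lifts, necessarily uniquely, to a section $x'$ of the middle term over $C\times S$.

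Such a lift is horizontal, since $x'-\sigma^*x'$ is a section of $\sigma^*\mathcal H'(\Lambda_1^\perp)$. Conversely, every horizontal section lies in $\mathcal H'^\flat$. By Lemma 4.1 with the factors exchanged, $W$ is the disjoint union of the correspondences $[KgK]$ with $g\in G_m$ and $g^{-1}\in y+\Lambda_1^\perp$. It is thus smooth of codimension $d$, and
$$T(1_m\Phi^*)=\mathrm{vol}(K)\,\mathrm{vol}(\Lambda_1)\,[W].$$
Modulo decomposable classes, Proposition 3.1(2) gives
$$T(1_m\Phi)=\mathrm{vol}(K)\,(-1)^dq^\rho\,[W].$$
By (4.1), $q^\rho=q^{nm}\mathrm{vol}(\Lambda_1)$, and the formula follows.

**General $\chi$.** Enlarge $N'$ to contain the conductor of $\chi$. The line bundle $\mathrm{Nrd}\,\mathcal E\otimes(\mathrm{Nrd}\,\mathcal E')^{-1}$ is trivialized along $N'$. It is isomorphic to its Frobenius pull-back, compatibly with this trivialization. It therefore defines a locally constant function from $Y$ to the ray class group $\mathrm{Pic}_{N'}(\mathbb F_q)$, whose value on $[KgK]$ is the class of $\mathrm{Nrd}\,g$.

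Multiply the identity already proved by the composite of this function with $\chi$. The components of $Y$ are products, so decomposable classes remain decomposable. ∎

## 5. Proof of Theorem 1.8

We have no a priori bound on the Hecke eigenvalues in $\mathcal V$. We therefore need the converse theorems of [JL, JPSS1] for formal Euler products. Their proofs apply in this form over a function field, as we now check.

**Lemma 5.1.** *Let $n\in\{2,3\}$. Let $\Pi$ be an irreducible admissible representation of $GL_n(\mathbb A)$ whose central character is trivial on $F^\times$. Suppose that, for each finite order character $\chi$ of $\mathbb A^\times/F^\times$, the formal series $L(s,\Pi\otimes\chi)$ and $L(s,\Pi^\vee\otimes\chi^{-1})$ are polynomials in $q^{-s}$, and that*
$$L(s,\Pi\otimes\chi)=\varepsilon(s,\Pi\otimes\chi)\,L(1-s,\Pi^\vee\otimes\chi^{-1}).$$
*Then $\Pi$ is cuspidal automorphic.*

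*Proof.* Let $\Xi_v$ be the standard module with Langlands quotient $\Pi_v$. The representation $\Xi=\otimes\Xi_v$ has an injective Whittaker model for a character $\psi$ of $\mathbb A/F$ [JS]. For $W$ in this model, put
$$W_1(g)=\sum_{b\in F^\times}W(\mathrm{diag}(b,1_{n-1})g),\qquad W_2(g)=\sum_{b\in F^\times}W(\mathrm{diag}(1_{n-1},b)g).$$
There are no archimedean places, so the support conditions on Whittaker functions make all sums in this proof locally finite.

By the local theory for $GL_n\times GL_1$ [JPSS2], the hypothesis says that the two global zeta integrals of $W$ are equal Laurent polynomials. Compare their coefficients and apply Fourier inversion on the compact group of idele classes of norm one.

For $n=2$, this gives $W_1(g)=W_2(wg)=W_1(wg)$, where $w$ is the transposition. Hence $W_1$ is a cusp form.

For $n=3$, let $s_1,s_2$ be the simple transpositions and $u_{ij}$ the root subgroups. We obtain
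$$W_1(g)=\int_{\mathbb A}W_2(s_2s_1s_2u_{12}(x)s_2g)\,dx,$$
or equivalently
$$W_1(s_1g)=\int_{\mathbb A}W_2(s_2u_{23}(x)g)\,dx.\tag{5.1}$$
The integrand is locally constant with compact support [JPSS2, Lemma 2.6]. Let $\gamma$ run over $GL_2(F)$ modulo upper unipotent matrices on the left, and put
$$U_1(g)=\sum_\gamma W(\mathrm{diag}(\gamma,1)g),\qquad U_2(g)=\sum_\gamma W(\mathrm{diag}(1,\gamma)g).$$
These functions are invariant under the $F$-points of the two standard maximal parabolic subgroups, respectively. Each has zero constant term along its own parabolic.

Expand both along $u_{13}(\mathbb A/F)$. Both constant terms are the sum of $W$ over the rational diagonal torus modulo the centre. The coefficients of $\psi$ are
$$\sum_{b\in F}W_1(s_1u_{12}(b)g)\qquad\text{and}\qquad\sum_{b\in F}W_2(s_2u_{23}(b)g).$$
Since $u_{23}(x)u_{12}(b)=u_{12}(b)u_{13}(-bx)u_{23}(x)$, formula (5.1) turns the first sum into
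$$\sum_{b\in F}\int_{\mathbb A}\psi(-bx)\,W_2(s_2u_{23}(x)g)\,dx.$$
By Poisson summation, this equals the second sum. The other nontrivial characters are conjugate to $\psi$ under the rational torus. Thus $U_1=U_2$, and this function is a cusp form with Whittaker coefficient $W$.

In both cases, $\Xi$ embeds in the semisimple space of cusp forms with the given central character. So does its quotient $\Pi$. ∎

Now let $\pi$ be an irreducible subquotient of $\mathcal V$. Like every irreducible smooth representation of $G$, it is admissible and factors as $\otimes'\pi_v$. Its central character is trivial on $F^\times a^{\mathbb Z}$, and so has finite order. Put $\Pi_v=\pi_v$ if $\mathbb B_v$ is split, and $\Pi_v=\mathrm{JL}(\pi_v)$ otherwise.

For a matrix coefficient $c$ of $\pi\otimes\chi$, consider the formal series
$$Z(s,\Phi,c)=\sum_mq^{-m(s+\frac{n-1}2)}\int_{G_m}\Phi(g)c(g)\,dg.$$
Theorem 1.7 gives an identity of operators on $\mathcal V$, and hence on $\pi$. With $c^\vee(g)=c(g^{-1})$, it says that, term by term,
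$$Z(s,\Phi,c)=(-1)^dZ(1-s,\widehat\Phi,c^\vee).\tag{5.2}$$
The left side has finitely many negative powers of $q^{-s}$, and the right side has finitely many positive powers. Both are therefore Laurent polynomials.

For factorizable data, both series are formal Euler products. We use the following local facts ([GJ, Thm. 3.3], [Bad], [ABPS, Thm. 2.2]). The local integrals span the fractional ideal generated by $L(s,\Pi_v\otimes\chi_v)$. They equal this factor for unramified data. They satisfy
$$\frac{Z_v(1-s,\widehat\Phi_v,c_v^\vee)}{L(1-s,\Pi_v^\vee\otimes\chi_v^{-1})}=h_v\,\varepsilon(s,\Pi_v\otimes\chi_v,\psi_v)\,\frac{Z_v(s,\Phi_v,c_v)}{L(s,\Pi_v\otimes\chi_v)},$$
where $h_v=1$ if $\mathbb B_v$ is split, and $h_v=(-1)^{n-1}$ if it is a division algebra.

It follows that both global $L$-series are polynomials. By (5.2), they satisfy the functional equation up to the sign $(-1)^d\prod_vh_v$. This sign is $1$ for $n=3$, since $d$ is even, and for $n=2$ by (2.1). Lemma 5.1 finishes the proof. ∎

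**Corollary 5.2.** *Let $n\in\{2,3\}$, and let $\Sigma\subset C^\circ\setminus N$ be a finite set of closed points. The image $R_\Sigma$ of the spherical Hecke algebra at $\Sigma$ in $\overline{\rm Corr}(X_N)_{\mathbb C}$ is finite dimensional. Each of its characters comes from an irreducible subquotient $\pi$ of $\mathcal V$ with $\pi^{K_N}\neq0$, and has Satake parameters of absolute value $1$.*

*Proof.* Let $R$ be the image of the full Hecke algebra of level $K_N$. It has countable dimension, and $R_\Sigma$ is central in it. As a Hecke module, $R$ is contained in $\mathcal V^{K_N}=\overline{\rm Corr}(X_N)_{\mathbb C}$. Every simple $R$-module is therefore $\pi^{K_N}$ for an irreducible subquotient $\pi$ of $\mathcal V$.

A cuspidal representation of $GL_n(\mathbb A)$ with central character of finite order is tempered at every place [Laf2, Thm. VI.10]. By Theorem 1.8, the Satake parameters of $\pi$ have absolute value $1$.

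Let $t\in R_\Sigma$. If $t-\lambda$ is not invertible in $R$, it kills a simple module, so $\lambda$ lies in a fixed bounded set. Thus there are uncountably many elements $(t-\lambda)^{-1}$ in $R$. They are linearly dependent, which forces $t$ to be algebraic; this is Amitsur's argument. Being commutative and finitely generated, $R_\Sigma$ is finite dimensional.

Each character of $R_\Sigma$ determines a nonzero central idempotent of $R$. It therefore occurs in a simple $R$-module. ∎

## 6. Proof of Theorem 1.6

Lift the legs of $X$ to nonconstant points of $C$ over $\bar k[[t]]$. This gives a smooth projective scheme $\mathcal X$ with special fibre $X_{\bar k}$, whose geometric generic fibre has generic legs. Let $\mathrm{sp}$ be the specialization homomorphism on correspondences [Ful, §20.3].

Put $f_i=\deg x_i$ and $q_i=q^{f_i}$, and let $\varpi_i$ be a uniformizer at $x_i$. For $0\le j\le n$, let $T_{i,j}$ be the Hecke correspondence of $\mathrm{diag}(\varpi_i^{\epsilon_i}1_j,1_{n-j})$ at $x_i$.

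Write $\tau^m$ for the $m$-fold iterate of $\tau$. Let $\varphi_i\colon X_{\bar k}\to X_{\bar k}$ be the morphism which replaces $\mathcal E$, along $x_i$ only, with $\tau^{f_i}(\sigma^{f_i*}\mathcal E)$. The result is a shtuka with the same legs, since near $x_i$ it is isomorphic to $\sigma^{f_i*}(\mathcal E,\tau)$.

**Proposition 6.1.** *The correspondences $\varphi_i$ and $\mathrm{sp}(T_{i,j})$ all commute, and*
$$\sum_{j=0}^n(-1)^jq_i^{j(j-1)/2}\,\mathrm{sp}(T_{i,j})\,\varphi_i^{\,n-j}=0.$$

*Proof.* We drop the index $i$ and assume that $\epsilon=1$. For $\epsilon=-1$, apply the same argument to the dual of the module $M$ below.

Let $s$ be a point of $X$ over an algebraically closed field $L$. By Morita equivalence, its completion along $x$ is a free $\mathcal O_x\widehat\otimes L$-module $M$ of rank $n$, with a map $\tau\colon\sigma^*M\to M$ whose cokernel has length one. There is a functorial decomposition $M=M^{\rm et}\oplus M^0$, with $\tau$ bijective on $M^{\rm et}$ and topologically nilpotent on $M^0$. Call $s$ *ordinary* if $M^0$ has rank one.

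*Ordinary points are dense.* On the fibres at the leg, the kernel of $\tau$ is a line and the image of $\sigma^*(\tau^{2f-1})$ is a hyperplane. The point is non-ordinary exactly when the line lies in the hyperplane. In a first order deformation the hyperplane is constant, being a Frobenius pull-back, while the line moves freely by §2.2. So the inclusion cannot hold on a whole component of the smooth variety $X_{\bar k}$.

*The closure of $T_j$ in $\mathcal X\times\mathcal X$ is finite over the first factor.* The finiteness in Proposition 3.1(1) holds over any base. Applied to a sufficiently positive twist of the bundle of homomorphisms, it shows that horizontal homomorphisms extend over valuation rings. A point of the closure is therefore a pair of shtukas with $\mathcal E(-x)\subset\mathcal E'\subset\mathcal E$.

For fixed $s$, there are only finitely many $\tau$-stable modules $\varpi M\subset M'\subset M$. Indeed, the étale part of $M'$ corresponds to a subspace of a finite vector space. On $M^0/\varpi$, the map $\tau$ is nilpotent with one-dimensional cokernel, so its stable subspaces are the images of its powers.

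Thus $\mathrm{sp}(T_j)$ is represented by a finite correspondence, and it suffices to check the assertions on ordinary geometric points. The value at $s$ is computed by lifting $s$ to $\mathcal X(L[[t]])$, applying $T_j$, and specializing.

*Computation at an ordinary point.* Let $\mathsf T\simeq\mathcal O_x^n$ be the module of $\tau$-invariants of the geometric generic fibre of the lift. The $\tau$-invariants of $M$ lift uniquely, since $\sigma$ is a $t$-adic contraction. They form a saturated sublattice $\mathsf T^{\rm et}\subset\mathsf T$ of rank $n-1$.

The terms of $T_j$ correspond to the sublattices $\mathsf T'$ with $\mathsf T/\mathsf T'\simeq\kappa(x)^j$. Let $M'\subset M$ be the specialization of such a term. Its invariants lift to a saturated sublattice of $\mathsf T'$, of rank $n-1$ and contained in $\mathsf T^{\rm et}$. So its étale part corresponds to $\mathsf T'\cap\mathsf T^{\rm et}$. By comparing colengths, its other part is $M^0$ if $\mathsf T'$ maps onto $\mathsf T/\mathsf T^{\rm et}$, and $\varpi M^0$ otherwise.

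Let $t_j$ be the operator which sums over the sublattices of $\mathsf T^{\rm et}$ with quotient $\kappa(x)^j$, leaving $M^0$ unchanged. Put $t_{-1}=t_n=0$. The morphism $\varphi$ replaces $M^0$ with $\varpi M^0$ and commutes with the $t_j$.

In the first case above, each intersection $\mathsf T'\cap\mathsf T^{\rm et}$ arises from $q_x^j$ lattices, where $q_x=|\kappa(x)|$. In the second case it arises from exactly one. Hence
$$\mathrm{sp}(T_j)=q_x^j\,t_j+\varphi\,t_{j-1}$$
on ordinary points. The sum in the statement now telescopes to zero. The same formula gives the commutativity, because modifications at distinct places commute. ∎

On a spherical representation with Satake parameters $\alpha_1,\dots,\alpha_n$, the polynomial
$$\sum_j(-1)^jq_i^{j(j-1)/2}T_{i,j}\,t^{n-j}$$
has roots $q_i^{(n-1)/2}\alpha_\nu^{\epsilon_i}$. By Corollary 5.2 and Proposition 6.1, the $\varphi_i$ and the $\mathrm{sp}(T_{i,j})$ generate a finite dimensional commutative subalgebra of $\overline{\rm Corr}(X_{\bar k})_{\mathbb C}$. Each of its characters sends $\varphi_i$ to $q_i^{(n-1)/2}\alpha(x_i)^{\epsilon_i}$. Here the $\alpha(x_i)$ are Satake parameters at the $x_i$ of a single representation $\pi$ as in Corollary 5.2.

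Let $m$ be divisible by $n$ and by $[k:\mathbb F_q]$. The map $\tau^m$ identifies $(\sigma^{m*}\mathcal E)\mathfrak P^{em}$ with the image of $\mathcal E$ under $\prod_i\varphi_i^{m/f_i}$. Hence $\mathrm{Fr}^{m/[k:\mathbb F_q]}$ and $\prod_i\varphi_i^{m/f_i}$ differ by the action of the central element $\delta_\infty^{em}$. This element commutes with both and has finite order on $X_{\bar k}$.

A power of $\mathrm{Fr}$ therefore lies in our finite dimensional algebra. Let $Q\in\mathbb Q[t]$ be the minimal polynomial of $\mathrm{Fr}$ in $\overline{\rm Corr}(X_{\bar k})$. Each root of $Q$ has the form
$$\zeta\,|k|^{d/2}\prod_i\alpha(x_i)^{\epsilon_i[k:\mathbb F_q]/f_i},\tag{6.1}$$
with $\zeta$ a root of unity. Its absolute value is $|k|^{d/2}$. ∎

## 7. Proof of Theorem 1.1 and Corollary 1.2

The assertions descend from finite extensions of $k$ by taking Galois invariants. After such an extension, with the roots of $Q$ raised to the corresponding power, Theorem 1.6 gives an identity over $k$:
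$$Q(\mathrm{Fr})=\sum_\nu\alpha_\nu\times\beta_\nu\qquad\text{in }CH^d(X\times X).$$

We now use Soulé's argument. The pull-back $\mathrm{Fr}^*$ acts on $CH^j(X,i)$ as multiplication by $|k|^j$; see [Sou, Gei]. Let $\mathrm{pr}\colon X\to\mathrm{Spec}\,k$ be the structure map. Every $\gamma\in CH^j(X,i)$ satisfies
$$Q(|k|^j)\,\gamma=\sum_\nu\alpha_\nu\cdot\mathrm{pr}^*\mathrm{pr}_*(\beta_\nu\gamma).\tag{7.1}$$
Since $j\ne d/2$, we have $Q(|k|^j)\ne0$. This is the only use of that hypothesis.

If $i\ge1$, then $\mathrm{pr}_*(\beta_\nu\gamma)$ lies in $K_i(k)_{\mathbb Q}$, which is zero [Qui]. This proves (1).

If $i=0$, the coefficients on the right of (7.1) are intersection numbers of $\gamma$. This proves (2). After extending scalars, it also shows that the $l$-adic cycle map on $CH^j(X)\otimes\mathbb Q_l$ is injective.

Let $H$ be the generalized eigenspace of $\mathrm{Fr}^*$ for the eigenvalue $|k|^j$, in $l$-adic or crystalline cohomology of degree $2j$. The operator $Q(\mathrm{Fr}^*)$ is invertible on $H$, and its image lies in the span of the classes of the $\alpha_\nu$. So $H$ is spanned by algebraic classes.

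This gives $T^l(X)$ in codimension $j$. It also gives $T^p(X)$, by the linearization in [Tab, §4]. Finally, the order of the pole of $\zeta(X,s)$ at $j$ is $\dim H=\dim CH^j(X)$. This proves (3).

Corollary 1.2(1) is immediate. If $d=2$, then $n\le3$ and only the weight $j=1$ remains. In that weight, $CH^1(X,1)=\mathcal O(X)^\times\otimes\mathbb Q=0$, and $CH^1(X,i)=0$ for $i\ge2$. Moreover, the group of numerically trivial line bundles on $X$ is finite. ∎

## 8. Proof of Theorem 1.3

By §7, it suffices to arrange that no number (6.1) is $|k|^{d/2}$ times a root of unity.

Only finitely many representations $\pi$ can occur, independently of $x_1$. Indeed, their central characters lie in a finite set. At the ramified places of $\mathbb B$ there are finitely many possible local components, and elsewhere the level is bounded by $N$. Their transfers $\Pi$ thus occur in a finite dimensional space of cusp forms.

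Let $v_0$ be a ramified place of $D$ outside $N$. Then $\pi_{v_0}$ is an unramified character, so $\Pi_{v_0}$ is a twist of the Steinberg representation. The pure rank two $l$-adic sheaf attached to $\Pi$ has nontrivial unipotent monodromy at $v_0$, by local-global compatibility [Laf2, Cor. VII.5]. The identity component of its geometric monodromy group is semisimple, and hence equals $SL_2$.

By Deligne's equidistribution theorem [Del, Thm. 3.5.3], the ratios of the two Satake parameters of $\Pi$ at the points of degree $f$ become equidistributed, as $f\to\infty$, for the Sato–Tate measure. This measure has no atoms.

Suppose that (6.1) is $|k|^{d/2}$ times a root of unity. Then
$$\alpha(x_1)=\zeta'\beta^{f_1},$$
where $\zeta'$ is a root of unity, and $\beta$ lies in a finite set of algebraic numbers determined by $x_2,\dots,x_r$ and the representations $\Pi$. The Hecke eigenvalues of each $\Pi$ lie in a number field [Laf2, Thm. VII.6]. So $\alpha(x_1)$ has bounded degree over $\mathbb Q$, and $\zeta'$ has bounded order.

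For $x_1$ of a given degree, the ratio of the Satake parameters must therefore lie in a set whose cardinality is bounded independently of that degree. By equidistribution, the proportion of such points tends to zero. ∎
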